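\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[boxed]{algorithm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\sP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathfrak I}
\newcommand{\Reg}{\mathfrak R}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dist}{\operatorname{dist}}

\title{\Large\textbf{Bandit Swap Regret and the Information Ratio}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax swap regret of $k$-armed adversarial bandits up to a universal constant factor.
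For horizons $n \geq k^2 \log k$ it has order $k \sqrt{n/\log k}\, \log\log k$, whereas the best previous
lower and upper bounds had orders $\sqrt{kn\log k}$ and $k\sqrt n$. The upper bound comes from a new bound on the
information ratio, which minimax duality turns into a version of follow the regularised leader. The lower bound
uses an oblivious adversary. The same arguments give the rate for every horizon $n \geq k$.
\end{abstract}

\section{Introduction}

A learner has small swap regret if it would gain little by consistently replacing each of its actions with another.
This is the property that drives repeated play towards correlated equilibrium \citep{FV97,HM00,BM07}.
With full information, the optimal rate for long horizons is well understood. With bandit feedback, the upper and lower bounds
have differed for two decades by roughly the square root of the number of actions. We close this gap, and it turns out that neither
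bound was tight. Our main tool for the upper bound is the idea of \citet{LG21} that a bound on a Bayesian information ratio
certifies the existence of good loss estimators for an adversarial algorithm.

The game has $k$ arms and lasts $n$ rounds. An adversary fixes loss vectors $z_1,\ldots,z_n \in [0,1]^k$.
In round $t$ the learner draws an arm $A_t$ from a distribution that depends on its past, and then sees only $z_{t,A_t}$.
The regret of a policy $\pi$ against a map $\phi : [k] \to [k]$ and the minimax swap regret are
\begin{align*}
\Reg_n(\pi, (z_t), \phi) &= \E\left[\sum_{t=1}^n \big(z_{t,A_t} - z_{t,\phi(A_t)}\big)\right]\,, &
\Reg_n^\star &= \inf_\pi \sup_{(z_t)} \max_\phi \Reg_n(\pi, (z_t), \phi)\,.
\end{align*}
Restricting to constant maps gives the usual external regret.

\paragraph{Contributions}
We prove the following theorem, where $\asymp$ means equality up to universal constant factors.

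\begin{theorem}\label{thm:main}
There is a universal constant $k_0$ such that for all $n \geq k \geq k_0$,
\begin{align*}
\Reg_n^\star \asymp
\begin{cases}
n & \text{if } n \leq k \log k\,, \\[0.15cm]
\dfrac{n \log\log k}{\log(n/k)} & \text{if } k \log k \leq n \leq k^2 \log k\,, \\[0.35cm]
\dfrac{k \sqrt{n}\, \log\log k}{\sqrt{\log k}} & \text{if } n \geq k^2 \log k\,.
\end{cases}
\end{align*}
\end{theorem}

In particular, no policy has swap regret $O(k^{1-\epsilon}\sqrt n)$ for any $\epsilon > 0$, and yet $o(k)\sqrt n$ is attainable.
The lower bounds hold a fortiori when the adversary is adaptive or the maximum over $\phi$ is moved inside the expectation.
The upper bounds also hold for adaptive adversaries, but we prove them only with the maximum outside, and we make no claim of computational efficiency.

The two halves of the proof describe the same phenomenon. The posterior distribution of $\phi$ defines a Markov chain on the arms,
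and the transitions that are expensive to learn about lead from a heavily played arm to a rarely played one. For the upper bound we show that such transitions
carry, on average, only an $O(\log\log k/\log k)$ fraction of the stationary flow. For the lower bound we build a prior under which the chain makes
such a transition every $O(\log k/\log\log k)$ steps.

\paragraph{Related work}
The reduction of \citet{BM07} gives swap regret $O(\sqrt{k^3 n\log k})$ for bandits. \citet{Sto05} obtained $O(k\sqrt{n \log k})$,
and \citet{Ito20} improved this to $O(k\sqrt n)$ with an efficient algorithm. Lower bounds of order $\sqrt{kn}$ \citep{BM07} and
$\sqrt{kn\log k}$ \citep{Ito20} were proved for versions of the full information game, and we know of no larger lower bound for bandits.
\citet{DDFG24} and \citet{PR24} discovered that the classical algorithms are far from optimal for short horizons.
The former show that $k(\log(k)/\epsilon)^{O(1/\epsilon)}$ bandit rounds suffice for average swap regret $\epsilon$. This is essentially the upper bound
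in the middle case of Theorem~\ref{thm:main}, so in that case only the lower bound is new.
Both papers prove full information lower bounds using an adversary that traverses a tree, a device that we borrow.
More recent work treats combinatorial bandits \citep{KPMP26}, convex losses \citep{HSW26} and self-play \citep{Tsu26}.

The information ratio is due to \citet{RV14}. It was combined with minimax duality by \citet{BDKP15}, extended to general potentials by
\citet{LS19} and made data-dependent by \citet{BS20}. Exploration by optimisation was proposed by \citet{LS20a}, and \citet{LG21} proved that its value is
controlled by the information ratio. Sections~\ref{sec:exo} and~\ref{sec:stab} adapt their argument, in its data-dependent form, to swap regret.
Playing a stationary distribution is the standard approach to swap regret \citep{BM07}, and Tsallis-type potentials for bandits go back to \citet{AB09}.

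\section{Notation and conventions}

Let $[k] = \{1,\ldots,k\}$, let $\sP$ be the set of probability vectors on $[k]$ and let $\sP_+$ contain those with full support.
The set of $k \times k$ row-stochastic matrices is $\cQ$, and $\ip{q,y} = \sum_{i,j} q_{ij} y_{ij}$.
A map $\phi : [k] \to [k]$ is identified with the matrix in $\cQ$ that has $\phi_{ij} = 1$ when $\phi(i) = j$.
A vector $p \in \sP$ is stationary for $q \in \cQ$ if $\sum_i p_i q_{ij} = p_j$ for all $j$. Every $q \in \cQ$ has a stationary vector.
Relative entropy is denoted by $\KL$, and $(x)_+ = \max(x,0)$. We abbreviate
\begin{align*}
L = \log k \qquad \text{and} \qquad s = 1/\log L\,,
\end{align*}
and assume that $k$ is large enough that $\log L \geq 2$. Thus $s \leq 1/2$ and $L^s = e$.

\paragraph{Potentials}
The upper bound has three parameters, $\eta > 0$, $b \geq 0$ and $\rho \in [e, k]$, which are tuned at the end.
For weights $w \in [1,\infty)^k$, define a continuous convex function on $\cQ$ by
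\begin{align*}
F_w(q) = \frac1\eta \sum_{i} w_i \Big(L + \sum_j q_{ij} \log q_{ij}\Big) + \frac{b}{s(1-s)} \sum_i \Big(k - \sum_j (k q_{ij})^s\Big)\,.
\end{align*}
By Jensen's inequality, the first bracket lies in $[0,L]$ and the second in $[0,k]$. Hence $F_w$ is non-decreasing in $w$ and
\begin{align}
0 \leq F_w(q) \leq \frac{L}{\eta} \sum_i w_i + 2bk^2 \log L\,. \label{eq:range}
\end{align}
Its conjugate is $\Psi_w(y) = \max_{q \in \cQ} (\ip{q,y} - F_w(q))$, which is finite and convex on $\R^{k\times k}$. Finally, let
\begin{align*}
\gamma &= \min\{1, 2/b\}\,, & \alpha &= \frac{\eta\rho}{2} + \frac{\gamma(1 + \log L)}{\log \rho}\,, & \kappa &= \frac{\gamma}{L \log \rho}\,,
\end{align*}
with $\gamma = 1$ when $b = 0$.

\section{An information ratio for swap regret}\label{sec:info}

We begin with a single round of a Bayesian game in which the losses and the comparator are both random.
Let $(Z, \Phi)$ have an arbitrary joint law $\nu$ on $\{0,1\}^k \times [k]^{[k]}$. Define
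\begin{align*}
q &= \E[\Phi]\,, & Q^a &= \E[\Phi \mid Z_a]\,, & \cI_a &= \E[F_w(Q^a)] - F_w(q)\,.
\end{align*}
So $q$ is the prior mean of the comparator, $Q^a$ is its posterior mean after playing arm $a$, and $\cI_a$ is the information gained. Our bound contains a
data-dependent term,
\begin{align*}
\beta_w(\phi, p) = \sum_{i} w_i \frac{p_{\phi(i)}}{w_{\phi(i)}}\,.
\end{align*}
It can be large in a single round, but it will be $O(L)$ on average once $w$ records how much each arm has been played.
The next theorem is an information ratio bound in additive form.

\begin{theorem}\label{thm:info}
For any $w \in [1,\infty)^k$, any $\nu$ and any $p \in \sP$ that is stationary for $q$,
\begin{align*}
\sum_a p_a \E[Z_a - Z_{\Phi(a)}] \leq \alpha + \kappa\, \E[\beta_w(\Phi, p)] + \sum_a p_a \cI_a\,.
\end{align*}
\end{theorem}

The proof needs a lemma about stationary flows. Put $m_{ij} = p_i q_{ij}$ and $x_i = p_i/w_i$.
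Then $m$ is a probability distribution on pairs, and both its marginals equal $p$. In particular $m_{ij} \leq \min(p_i, p_j)$.
For the rest of this section, sums over pairs run only over those with $m_{ij} > 0$, for which $x_i$, $x_j$ and $q_{ij}$ are positive.
Call such a pair \emph{steep} if $x_i > \rho x_j$, and let $\theta$ be the total $m$-mass of the steep pairs.

\begin{lemma}\label{lem:flow}
Let $\bar\beta = \E[\beta_w(\Phi,p)]$. Then $\theta \log \rho \leq \log(1 + \bar\beta) \leq \log L + \bar\beta/L$.
\end{lemma}

\begin{proof}
The marginals of $m$ agree, so $\sum_{i,j} m_{ij} \log(x_i/x_j) = 0$. The positive and negative parts of this sum are therefore equal, and
\begin{align*}
\theta \log \rho
\leq \sum_{i,j} m_{ij} \Big(\log \frac{x_i}{x_j}\Big)_+
= \sum_{i,j} m_{ij} \Big(\log \frac{x_j}{x_i}\Big)_+
\leq \log\Big(1 + \sum_{i,j} m_{ij} \frac{x_j}{x_i}\Big)\,,
\end{align*}
where the last step uses $(\log t)_+ \leq \log(1+t)$ and Jensen's inequality.
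Since $m_{ij} x_j/x_i = w_i q_{ij} p_j/w_j$, the final sum is at most $\bar\beta$.
The second claim follows from $\log t \leq \log L + t/L - 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:info}]
Let $\delta_{ij} = \E[(1 - Q^j_{ij}/q_{ij})_+] \in [0,1]$. We express both the regret and the information in terms of these numbers and compare them pair by pair.

\paragraph{Step 1: Regret and information}
By stationarity, the tower rule and the fact that $Z_j \in [0,1]$,
\begin{align}
\sum_a p_a \E[Z_a - Z_{\Phi(a)}]
&= \sum_{i,j} p_i \E[(q_{ij} - \Phi_{ij}) Z_j] \nonumber \\
&= \sum_{i,j} p_i \E[(q_{ij} - Q^j_{ij}) Z_j]
\leq \sum_{i,j} m_{ij} \delta_{ij}\,. \label{eq:regret}
\end{align}
Up to an additive constant, $F_w$ is a sum of convex functions of single entries. The function $f_i$ applied to the entries of row $i$ satisfies
$t^2 f_i''(t) = w_i t/\eta + b(kt)^s$, and $f_i''$ is decreasing.
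Every entry makes a non-negative contribution to $\cI_j$ by Jensen's inequality. Keeping only entries in column $j$ and applying
Lemma~\ref{lem:taylor} in the appendix gives
\begin{align}
\sum_j p_j \cI_j \geq \sum_{i,j} \left(\frac{p_j w_i q_{ij}}{2\eta} + \frac{b\, p_j (kq_{ij})^s}{2}\right) \delta_{ij}^2\,. \label{eq:info}
\end{align}
Write $J_{ij}$ for the summand on the right-hand side.

\paragraph{Step 2: Pairs that are not steep}
For these pairs, the AM--GM inequality and $w_j \geq 1$ show that
\begin{align*}
m_{ij} \delta_{ij}
\leq \frac{p_j w_i q_{ij} \delta_{ij}^2}{2\eta} + \frac{\eta\, p_i^2 q_{ij}}{2 p_j w_i}
\leq J_{ij} + \frac{\eta\, m_{ij}}{2} \cdot \frac{x_i}{x_j w_j}
\leq J_{ij} + \frac{\eta\rho}{2} m_{ij}\,.
\end{align*}
Their total contribution to $\sum_{i,j} (m_{ij}\delta_{ij} - J_{ij})$ is therefore at most $\eta\rho/2$.

\paragraph{Step 3: Steep pairs}
We claim that the steep pairs contribute at most $\gamma(\theta + 1/L)$. If $b \leq 2$, then $\gamma = 1$ and the claim follows from $\delta_{ij} \leq 1$.
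Suppose that $b > 2$. By the AM--GM inequality and $m_{ij} \leq p_j$,
\begin{align*}
m_{ij}\delta_{ij} \leq \frac{b\, m_{ij} (kq_{ij})^s \delta_{ij}^2}{2} + \frac{m_{ij} (kq_{ij})^{-s}}{2b} \leq J_{ij} + \frac{m_{ij} (kq_{ij})^{-s}}{2b}\,.
\end{align*}
If $kq_{ij} \geq 1/L$, then $m_{ij}(kq_{ij})^{-s} \leq e\, m_{ij}$. Otherwise
$m_{ij}(kq_{ij})^{-s} = (p_i/k)(kq_{ij})^{1-s} \leq e p_i/(kL)$.
Summing over the steep pairs gives a contribution of at most $e(\theta + 1/L)/(2b)$, which proves the claim.
Finally, Lemma~\ref{lem:flow} and $\log\rho \leq L$ give
\begin{align*}
\frac{\eta\rho}{2} + \gamma\Big(\theta + \frac1L\Big) \leq \frac{\eta\rho}{2} + \frac{\gamma(1 + \log L + \bar\beta/L)}{\log\rho} = \alpha + \kappa\bar\beta\,.
\end{align*}
Combining this with \eqref{eq:regret} and \eqref{eq:info} completes the proof.
\end{proof}

\section{Exploration by optimisation}\label{sec:exo}

Our policy is follow the regularised leader on $\cQ$, written in terms of the dual variable. It keeps a matrix $Y_t$, where $\ip{\phi, Y_t}$ plays the role of
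an estimate of the regret against $\phi$. The estimates may be biased, and they are chosen together with the sampling distribution by solving a convex program.

\paragraph{Optimisation problem}
Let $\cG$ be the space of functions $g : [k] \times \{0,1\} \to \R^{k\times k}$. Given $w \in [1,\infty)^k$ and $y \in \R^{k \times k}$, define
\begin{align*}
\Lambda_{w,y}(z,\phi,p,g)
&= \sum_a p_a (z_a - z_{\phi(a)}) - \kappa \beta_w(\phi,p) - \sum_a \ip{\phi, g(a,z_a)} \\
&\qquad + \sum_a p_a \left(\Psi_w\Big(y + \frac{g(a,z_a)}{p_a}\Big) - \Psi_w(y)\right)
\end{align*}
for $z \in \{0,1\}^k$, $\phi : [k] \to [k]$, $p \in \sP_+$ and $g \in \cG$.
The first line is linear in $(p,g)$ and the second is a sum of perspectives of convex functions. Hence $\Lambda_{w,y}$ is convex and continuous in $(p,g)$.
Section~\ref{sec:stab} shows that the optimisation step in Algorithm~\ref{alg:exo} always has a solution.

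\begin{algorithm}[ht]
\textbf{input:} horizon $n$ and parameters $\eta$, $b$, $\rho$

\textbf{initialise:} $Y_1 = 0$ and $w_1 = (1,\ldots,1)$

\textbf{for $t = 1$ to $n$:}

\qquad\textbf{optimise:} using a fixed rule, select $P_t \in \sP_+$ and $G_t \in \cG$ with
\begin{align*}
\max_{z,\phi} \Lambda_{w_t,Y_t}(z,\phi,P_t,G_t) \leq \alpha + 1/n
\end{align*}

\qquad\textbf{act:} play $A_t \sim P_t$ and draw $\sigma_t \sim \operatorname{Bernoulli}(z_{t,A_t})$

\qquad\textbf{update:} $Y_{t+1} = Y_t + G_t(A_t,\sigma_t)/P_{t,A_t}$ and $w_{t+1} = w_t + (k/n) P_t$
\caption{Exploration by optimisation for swap regret}\label{alg:exo}
\end{algorithm}

\begin{theorem}\label{thm:exo}
Suppose that $n \geq k$. For any losses, which may depend on past actions, and any fixed $\phi$, the regret of Algorithm~\ref{alg:exo} is at most
\begin{align*}
1 + n\alpha + 4\kappa n L + \frac{2kL}{\eta} + 2bk^2\log L\,.
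\end{align*}
\end{theorem}

\begin{proof}
The algorithm has finitely many possible states, so all the expectations below are finite.
We may take $\sigma_t = \tilde z_{t,A_t}$, where, given the past and $z_t$, the vector $\tilde z_t \in \{0,1\}^k$ has mean $z_t$ and is independent of $A_t$.
Then
\begin{align*}
z_{t,A_t} - z_{t,\phi(A_t)} - \kappa\beta_{w_t}(\phi,P_t) - \ip{\phi, Y_{t+1} - Y_t} + \Psi_{w_t}(Y_{t+1}) - \Psi_{w_t}(Y_t)
\end{align*}
has the same expectation as $\Lambda_{w_t,Y_t}(\tilde z_t,\phi,P_t,G_t)$, which is at most $\alpha + 1/n$. Summing over $t$ bounds the regret by
\begin{align*}
1 + n\alpha + \kappa\,\E\Bigg[\underbrace{\sum_{t=1}^n \beta_{w_t}(\phi,P_t)}_{\text{(A)}}\Bigg]
+ \E\Bigg[\underbrace{\ip{\phi,Y_{n+1}} - \sum_{t=1}^n \big(\Psi_{w_t}(Y_{t+1}) - \Psi_{w_t}(Y_t)\big)}_{\text{(B)}}\Bigg]\,.
\end{align*}
Each weight grows by at most $1$ per round and never exceeds $k+1$. By Lemma~\ref{lem:log} in the appendix, for every arm $j$,
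\begin{align*}
\sum_{t=1}^n \frac{P_{t,j}}{w_{t,j}} = \frac nk \sum_{t=1}^n \frac{w_{t+1,j} - w_{t,j}}{w_{t,j}} \leq \frac nk \log_2(k+1) \leq \frac{2nL}{k}\,.
\end{align*}
Since $w_{t,i} \leq w_{n+1,i}$ and $\sum_i w_{n+1,i} = 2k$, it follows that $\text{(A)} \leq 4nL$.
Next, monotonicity of $F_w$ in $w$ gives $\Psi_{w_t} \geq \Psi_{w_{t+1}}$, and $F_{w_1} \geq 0$ gives $\Psi_{w_1}(0) \leq 0$. Telescoping,
\begin{align*}
\text{(B)} \leq \ip{\phi,Y_{n+1}} - \Psi_{w_{n+1}}(Y_{n+1}) \leq F_{w_{n+1}}(\phi) \leq \frac{2kL}{\eta} + 2bk^2\log L\,,
\end{align*}
where the last inequality is \eqref{eq:range}.
\end{proof}

\section{From information to stability}\label{sec:stab}

We now use the duality argument of \citet{LG21} to convert Theorem~\ref{thm:info} into a bound on the value of the convex program.
The stationary distribution and the steep pairs depend on the prior in a complicated way. This causes no difficulty, because they are chosen only after the order of play has been reversed.

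\begin{theorem}\label{thm:dual}
For all $w \in [1,\infty)^k$ and $y \in \R^{k\times k}$,
\begin{align*}
\inf_{p \in \sP_+,\, g \in \cG}\, \max_{z,\phi} \Lambda_{w,y}(z,\phi,p,g) \leq \alpha\,.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor:upper}
For all $n \geq k$ and $\rho \in [e,k]$,
\begin{align*}
\Reg_n^\star \leq 1 + 2\sqrt{\rho k n L} + \min\left\{\frac{4n}{\log\rho},\ 8k\sqrt{\frac{n}{\log\rho}}\right\} \log L\,.
\end{align*}
\end{corollary}

\begin{proof}
Algorithm~\ref{alg:exo} is well defined by Theorem~\ref{thm:dual}. Substitute the values of $\alpha$ and $\kappa$ in Theorem~\ref{thm:exo} and use $5 + \log L \leq 4\log L$ to get
\begin{align*}
\Reg_n^\star \leq 1 + \frac{\eta\rho n}{2} + \frac{2kL}{\eta} + \left(2bk^2 + \frac{4\gamma n}{\log\rho}\right)\log L\,.
\end{align*}
Now take $\eta = 2\sqrt{kL/(\rho n)}$ and either $b = 0$ or $b = (2/k)\sqrt{n/\log\rho}$.
\end{proof}

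\begin{proof}[Proof of Theorem~\ref{thm:dual}]
There are finitely many pairs $(z,\phi)$, so their distributions $\nu$ form a compact simplex. The function
$\E_\nu[\Lambda_{w,y}(Z,\Phi,p,g)]$ is linear in $\nu$, and convex and continuous on the convex set $\sP_+ \times \cG$.
The minimax theorem of \citet{Sio58}, which needs only one of the two sets to be compact, gives
\begin{align*}
\inf_{p,g} \max_{z,\phi} \Lambda_{w,y}(z,\phi,p,g) = \sup_\nu \inf_{p,g} \E_\nu[\Lambda_{w,y}(Z,\Phi,p,g)]\,.
\end{align*}
Fix $\nu$ and $p \in \sP_+$, adopt the notation of Section~\ref{sec:info} and put $\zeta(a,\sigma) = g(a,\sigma)/p_a$.
By the tower rule, the last two sums in the definition of $\Lambda_{w,y}$ contribute
\begin{align}
\sum_a p_a \E\big[\Psi_w(y + \zeta(a,Z_a)) - \ip{Q^a, \zeta(a,Z_a)} - \Psi_w(y)\big] \label{eq:gterms}
\end{align}
to the expectation. Since $F_w$ is convex and continuous on the compact convex set $\cQ$, the Fenchel--Moreau theorem shows that for every $Q \in \cQ$,
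\begin{align*}
\inf_{\zeta \in \R^{k\times k}} \big(\Psi_w(y + \zeta) - \ip{Q,\zeta}\big) = \ip{Q,y} - F_w(Q)\,.
\end{align*}
The matrix $Q^a$ is a function of $Z_a$, and the values $\zeta(a,\sigma)$ can be chosen separately. Hence the infimum of \eqref{eq:gterms} over $g$ is
\begin{align*}
\sum_a p_a \big(\ip{q,y} - \E[F_w(Q^a)] - \Psi_w(y)\big) \leq -\sum_a p_a \cI_a\,,
\end{align*}
where we used $\Psi_w(y) \geq \ip{q,y} - F_w(q)$. Therefore
\begin{align*}
\inf_g \E_\nu[\Lambda_{w,y}(Z,\Phi,p,g)] \leq \sum_a p_a \E[Z_a - Z_{\Phi(a)}] - \kappa\,\E[\beta_w(\Phi,p)] - \sum_a p_a \cI_a\,.
\end{align*}
The right-hand side is linear in $p$, so its infimum over $\sP_+$ equals its minimum over $\sP$. By Theorem~\ref{thm:info}, this is at most $\alpha$.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

The adversary divides time into phases. Each phase has its own attractive arm, and it may also have a better arm hidden in a large pool.
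A learner that plays the attractive arms pays for a new bandit problem in every phase, because $\phi$ can correct each of them separately.
The difficulty is to punish every other arm as well. We do this by placing arms on a tree, in such a way that $\phi$ probably moves an arm towards the current
attractive one, whichever phase is being played.

\begin{definition}
Consider a finite rooted tree in which the children of each node are ordered and all leaves have the same depth $D \geq 2$.
The size of a leaf is $16$ and the size of a node with $d \geq 1$ children is $4^d$. The tree \emph{fits} if the sizes of its nodes sum to at most $k/2$.
\end{definition}

\begin{theorem}\label{thm:lower}
Suppose that a tree with depth $D$ and $M \leq n$ leaves fits. Then
\begin{align*}
\Reg_n^\star \geq \frac{n\Delta}{128 D}\,, \qquad \text{where} \quad \Delta = \frac1{100}\min\left\{1, \sqrt{\frac{kMD\log D}{n}}\right\}\,.
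\end{align*}
\end{theorem}

\begin{proof}
Fix a policy. We construct random losses and two random comparators, all independent of the policy's randomisation.

\paragraph{Step 1: Arms and phases}
Give the nodes disjoint sets of arms $S_v^0$, where $|S_v^0|$ is the size of $v$. The remaining arms form the \emph{pool}, which has at least $k/2 \geq 16M$ elements.
Make the following choices independently.
\begin{itemize}
\item For an internal node $v$ with $d$ children and $r = 1,\ldots,d$, let $S_v^r$ be a uniformly random subset of $S_v^{r-1}$ with $4^{d-r}$ elements.
Let $S_v^{d+1} = \emptyset$. The single element of $S_v^d$ is the \emph{champion} $c(v)$.
\item For a leaf $v$, let the champion $c(v)$ be uniform on $S_v^0$ and let $S_v^1 = \{c(v)\}$.
\item For the leaves $u$, draw \emph{hidden arms} $H_u$ from the pool uniformly without replacement, and draw independent fair bits $\xi_u$.
\end{itemize}
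There is one phase for each leaf, in left-to-right order, and each lasts $\tau = \lfloor n/M \rfloor$ rounds. All losses are zero in any rounds left over.
During phase $u$, a node is \emph{open} if it lies on the path from the root to $u$. It is \emph{waiting} if all its leaves come after $u$, and otherwise it is \emph{closed}.
The following arms are \emph{live} in phase $u$:
\begin{itemize}
\item all of $S_v^0$, when $v$ is waiting;
\item the set $S_v^r$, when $v$ is open and internal and its $r$th child is open;
\item the champion $c(u)$;
\item the set $U$ of pool arms that are not the hidden arm of an earlier leaf.
\end{itemize}
The other arms are \emph{dead}. Note that the champion of an open or waiting node is live, and that $|U| \geq \max(15M, k/3)$.

\paragraph{Step 2: Losses and comparators}
Leaves have height $0$ and the root has height $D$. Give an edge between heights $h$ and $h-1$ the length $\lambda_h = 2^{-h} + 1/D$, and let $\dist$ be the resulting
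metric on the tree. Every leaf is at the same distance $R \leq 2$ from the root. The \emph{level} of arm $a$ in phase $u$ is
\begin{align*}
\ell_u(a) =
\begin{cases}
\dist(v,u) & \text{if $a \in S_v^0$ is live}\,, \\
-1 & \text{if $a = H_u$ and $\xi_u = 1$}\,, \\
3 & \text{for all other $a \in U$}\,, \\
50 & \text{if $a$ is dead}\,.
\end{cases}
\end{align*}
In each round of phase $u$, the loss of arm $a$ has mean $1/2 + \Delta\ell_u(a) \in [0,1]$. Given the choices in Step 1, it is an independent Bernoulli variable if $a \in U$ and is deterministic otherwise.

The first comparator $\phi_0$ sends every arm to the champion of the root. The second comparator $\phi_1$ is defined as follows.
\begin{itemize}
\item If $v$ is not the root, then $S_v^0 \setminus S_v^1$ is sent to the champion of the parent of $v$.
\item If $v$ is internal and $r \geq 1$, then $S_v^r \setminus S_v^{r+1}$ is sent to the champion of the $r$th child of $v$.
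\item If $v$ is a leaf, then $c(v)$ is sent to $H_v$ when $\xi_v = 1$ and to itself when $\xi_v = 0$. The arm $H_v$ is sent to itself.
\item All remaining arms are sent to the champion of the root.
\end{itemize}

\paragraph{Step 3: The regret of each arm}
Let $\cF_u$ be generated by the live sets of all phases up to and including $u$, the pairs $(H_v,\xi_v)$ for leaves $v$ before $u$, and all losses and actions before phase $u$.
Let $\cF_u^+$ contain in addition $H_u$, $\xi_u$ and the losses and actions of phase $u$.
The losses and actions so far depend on the choices of Step 1 only through the listed live sets and pairs. Given $\cF_u^+$, the remaining choices can therefore still be generated as in Step 1.
Define
\begin{align*}
r_u(a) = \E[\ell_u(a) - \ell_u(\phi_1(a)) \mid \cF_u^+]\,.
\end{align*}
We bound this for each kind of arm.
\begin{enumerate}
\item[(a)] Let $a$ be live at an open internal node $v$ of height $h$, whose $r$th child is open. With probability at least $3/4$ we have $a \notin S_v^{r+1}$, and then $\phi_1(a)$
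is the champion of the open child. Otherwise it is the champion of a waiting child. Hence
$r_u(a) \geq \frac34\lambda_h - \frac14\lambda_h \geq 1/(2D)$.
\item[(b)] Let $a$ belong to a waiting internal node of height $h$. With probability $3/4$ it is sent to the champion of the parent, which is open or waiting and lies on the path to $u$.
Otherwise it is sent to the champion of a waiting child. Hence $r_u(a) = \frac34\lambda_{h+1} - \frac14\lambda_h \geq 1/(2D)$.
\item[(c)] Let $a$ belong to a waiting leaf. With probability $15/16$ it is sent to the champion of the parent. Otherwise it is sent to itself or to an arm of level $3$. Hence
$r_u(a) \geq \frac{15}{16}\lambda_1 - \frac3{16} \geq \frac14 \geq 1/(2D)$.
\item[(d)] Let $a \in U \setminus \{H_u\}$. It is the hidden arm of a later leaf with probability at most $M/(|U|-1) \leq 1/2$, and then it is fixed by $\phi_1$.
Otherwise its level drops by $3 - R \geq 1$. Hence $r_u(a) \geq 1/2$.
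\item[(e)] Finally, $r_u(c(u)) = \xi_u$ and $r_u(H_u) = 0$. Dead arms have the largest level, so $r_u(a) \geq 0$ for them.
\end{enumerate}
The purpose of $\phi_0$ is to punish the dead arms. Let
\begin{align}
\tilde r_u(a) = r_u(a) + \frac{\ell_u(a) - R + 3}{100D}\,. \label{eq:mix}
\end{align}
The added term is non-negative for every arm and is at least $1/(2D)$ for dead arms. In summary, $\tilde r_u \geq 0$ and
\begin{align}
\tilde r_u(a) \geq
\begin{cases}
\xi_u & \text{if } a = c(u)\,, \\
1/2 & \text{if } a \in U \setminus \{H_u\}\,, \\
1/(2D) & \text{if } a \notin U \cup \{c(u)\}\,.
\end{cases}
\label{eq:cases}
\end{align}

\paragraph{Step 4: The regret of each phase}
Let $W_u = \sum_t \tilde r_u(A_t)$, where the sum is over the rounds of phase $u$. We claim that
\begin{align}
\E[W_u \mid \cF_u] \geq \frac{\tau}{16D}\,. \label{eq:phase}
\end{align}
Condition on $\cF_u$ throughout this step. Then $H_u$ is uniform on $U$ and $\xi_u$ is an independent fair bit.
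Let $\bbP_0$ be the law of the learner's actions and observations in the phase given $\xi_u = 0$, and let $\E_0$ be the corresponding expectation.
For $j \in U$, let $\bbP^j$ be their law given $\xi_u = 1$ and $H_u = j$. Their law given $\xi_u = 1$ is $\bbP_1 = |U|^{-1}\sum_{j \in U} \bbP^j$.
Let $N_a$ be the number of plays of arm $a$ in the phase, let $N_U = \sum_{j \in U} N_j$, and let $B$ be the event that $N_{c(u)} \geq \tau/2$.

Given $\xi_u = 0$, the arm $H_u$ is independent of the learner's actions in the phase. By \eqref{eq:cases}, each play in $U$ then contributes at least
$\frac12(1 - 1/|U|) \geq 1/4 \geq 1/(2D)$ in expectation. There are three cases.

If $\E_0[N_U] \geq \tau/D$, then $\E[W_u] \geq \frac12 \cdot \frac14 \cdot \frac{\tau}{D}$.

If $\bbP_0(B) \leq 1/2$, then $\E_0[\tau - N_{c(u)}] \geq \tau/4$, and so $\E[W_u] \geq \frac12 \cdot \frac{\tau}{4} \cdot \frac1{2D}$.

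Suppose that neither holds. The relative entropy from a Bernoulli distribution with mean $1/2 + 3\Delta$ to one with mean $1/2 - \Delta$ is bounded by their $\chi^2$-divergence,
which is $16\Delta^2/(1/4 - \Delta^2) \leq 65\Delta^2$. Only the losses of arm $j$ are distributed differently under $\bbP_0$ and $\bbP^j$, so the chain rule for relative entropy gives
$\KL(\bbP_0,\bbP^j) \leq 65\Delta^2\E_0[N_j]$ \citep[Lemma 15.1]{LS20b}. By convexity, $\tau \leq n/M$ and the definition of $\Delta$,
\begin{align*}
\KL(\bbP_0,\bbP_1) \leq \frac{65\Delta^2\E_0[N_U]}{|U|} \leq \frac{195\Delta^2 n}{kMD} \leq \frac{\log D}{2}\,.
\end{align*}
Lemma~\ref{lem:kl} in the appendix now gives $\bbP_1(B) \geq 1/(4D)$. When $\xi_u = 1$, each play of $c(u)$ contributes at least $1$. Hence
$\E[W_u] \geq \frac12 \cdot \frac1{4D} \cdot \frac\tau2$, and \eqref{eq:phase} holds in all cases.

\paragraph{Step 5: Summing over phases}
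For $i \in \{0,1\}$, let $\bar\Reg_i = \E[\Reg_n(\pi,(z_t),\phi_i)]$, where the expectation is over the whole construction.
Given the choices in Step 1, the loss vector $z_t$ is independent of $A_t$. Moreover, $A_t$ is $\cF_u^+$-measurable when $t$ belongs to phase $u$.
Such a round therefore contributes $\Delta\E[r_u(A_t)]$ to $\bar\Reg_1$ and $\Delta\E[\ell_u(A_t) - R]$ to $\bar\Reg_0$. By \eqref{eq:mix}, \eqref{eq:phase} and $M\tau \geq n/2$,
\begin{align*}
\bar\Reg_1 + \frac{\bar\Reg_0}{100D}
= \Delta\sum_u \left(\E[W_u] - \frac{3\tau}{100D}\right)
\geq \frac{\Delta M\tau}{32D} \geq \frac{n\Delta}{64D}\,.
\end{align*}
Thus $\max(\bar\Reg_0,\bar\Reg_1) \geq n\Delta/(128D)$. Some fixed loss sequence and fixed comparator do at least as well as this average.
\end{proof}

\section{The minimax rate}\label{sec:rate}

It remains to choose $\rho$ in Corollary~\ref{cor:upper} and the tree in Theorem~\ref{thm:lower}. A good tree is shallow and has many leaves.
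The number of arms needed at a node is exponential in its degree, so large degrees are affordable only at heights where there are few nodes.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All implied constants are universal and $k$ is sufficiently large.

\paragraph{Step 1: Upper bounds}
If $n \leq kL^6$, then the claimed rate has order $n$ and the trivial bound $\Reg_n^\star \leq n$ suffices.
If $kL^6 \leq n \leq k^2L$, take $\rho = \sqrt{n/k} \in [e,k]$. Then $\sqrt{\rho knL} = n(k/n)^{1/4}\sqrt L \leq n/L$. Since $\log(n/k) \leq 2L$,
Corollary~\ref{cor:upper} gives $\Reg_n^\star = O(n\log L/\log(n/k))$.
If $n \geq k^2L$, take $\rho = \sqrt k$ to get
\begin{align*}
\Reg_n^\star \leq 1 + 2k^{3/4}\sqrt{nL} + 12k\sqrt{n/L}\,\log L = O\big(k\sqrt{n/L}\,\log L\big)\,.
\end{align*}

\paragraph{Step 2: Lower bound for $n \leq k^{3/2}$}
Let $d = \lfloor L/10 \rfloor$, so that $4^d \leq k^{1/7}$, and let $D \geq 2$ be the smallest integer with $d^D \geq n/k$.
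The complete $d$-ary tree of depth $D$ has $M = d^D \leq d^2\sqrt k$ leaves and at most $M$ internal nodes. Its total size is at most
$(16 + k^{1/7})d^2\sqrt k \leq k/2$, so it fits and $M \leq n$. Since $kM \geq n$ and $D\log D \geq 1$, we have $\Delta = 1/100$. Theorem~\ref{thm:lower} gives
\begin{align*}
\Reg_n^\star = \Omega\Big(\frac nD\Big) = \Omega\left(\frac{n}{1 + \log(n/k)/\log L}\right)\,,
\end{align*}
which is the claimed rate in this range.

\paragraph{Step 3: Lower bound for $n \geq k^{3/2}$}
For integers $2 \leq d \leq D$, consider the tree of depth $D$ in which the root has $d$ children and every node of height $h \in [D-1]$ has $h$ children.
It has $M = d\,(D-1)!$ leaves and $M/h!$ nodes of height $h < D$. Since $4^d \leq 11\,d! \leq 11M$, its total size is at most
\begin{align*}
16M + M\sum_{h \geq 1} \frac{4^h}{h!} + 11M \leq 81M\,.
\end{align*}
The possible values of $M$ are $2, 4, 6, 12, 18, 24, 48, \ldots$, and each is at most twice the previous one. So we can choose $M \in [k/324, k/162]$, and then the tree fits and $M \leq n$.
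Because $(D-1)! \leq M \leq D!$, we have $D \asymp L/\log L$ and $\log D \asymp \log L$. Theorem~\ref{thm:lower} gives
\begin{align*}
\Reg_n^\star = \Omega\left(\min\left\{\frac nD,\ k\sqrt{\frac{n\log D}{D}}\right\}\right)
= \Omega\left(\min\left\{\frac nL,\ k\sqrt{\frac nL}\right\}\log L\right)\,.
\end{align*}
The two terms in the last minimum are equal at $n = k^2L$, and $\log(n/k) \asymp L$ when $k^{3/2} \leq n \leq k^2L$. This gives the claimed rate in the remaining range.
\end{proof}

\section{Discussion}

\paragraph{Full information}
When $M \leq n < 2M$, every phase in Section~\ref{sec:lower} is a single round. Since $\cF_u$ contains all earlier loss vectors, the proof then applies to a learner with full information as well.
Using the tree from Step 3 of Section~\ref{sec:rate}, such a learner suffers swap regret $\Omega(n\log\log n/\log n)$ for large $n$ whenever $k \geq 162n$.
This sharpens the logarithmic factors in the lower bounds of \citet{DDFG24} and \citet{PR24}.

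\paragraph{Maximum inside the expectation}
For this stronger notion of regret, upper bounds of order $k\sqrt n$ up to logarithmic factors are known \citep{JLWY21}. Theorem~\ref{thm:main} shows that their polynomial
dependence on $k$ is optimal. We have not determined the logarithmic factors for that notion, and they may differ from ours.

\paragraph{Computation}
The program in Algorithm~\ref{alg:exo} is convex and has $O(k^3)$ variables, but its objective is a maximum of exponentially many terms.
The efficient algorithm of \citet{Ito20} is now known to be within a factor $O(\sqrt{\log k}/\log\log k)$ of optimal for $n \geq k^2\log k$.
We do not know whether that factor can be removed in polynomial time.

\appendix

\section{Technical inequalities}

The following three facts are standard. The last is the change-of-measure inequality behind lower bounds in the style of \citet{LR85}.

\begin{lemma}\label{lem:taylor}
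Let $f$ be continuous on $[0,1]$ and twice differentiable on $(0,1]$, with $f''$ non-negative and non-increasing. If $X \in [0,1]$ is a random variable with mean $x > 0$, then
\begin{align*}
\E[f(X)] - f(x) \geq \frac{x^2 f''(x)}{2} \big(\E[(1 - X/x)_+]\big)^2\,.
\end{align*}
\end{lemma}

\begin{proof}
For all $t \in [0,1]$ we have $f(t) - f(x) - f'(x)(t - x) \geq \frac12 f''(x)(x - t)_+^2$. This follows from convexity when $t \geq x$, from Taylor's theorem when $0 < t < x$,
and from continuity when $t = 0$. Substitute $t = X$, take expectations and apply Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:log}
If $v_1 = 1$ and $0 \leq v_{t+1} - v_t \leq 1$ for all $t$, then $\sum_{t=1}^n (v_{t+1} - v_t)/v_t \leq \log_2 v_{n+1}$.
\end{lemma}

\begin{proof}
Each summand lies in $[0,1]$, where $x \leq \log_2(1+x)$. The resulting sum telescopes.
\end{proof}

\begin{lemma}\label{lem:kl}
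If $\bbP$ and $\bbP'$ are probability measures and $\bbP(B) \geq 1/2$, then $\bbP'(B) \geq \frac14\exp(-2\KL(\bbP,\bbP'))$.
\end{lemma}

\begin{proof}
Apply the data processing inequality to the indicator of $B$. Since the binary entropy is at most $\log 2$,
\begin{align*}
\KL(\bbP,\bbP') \geq \bbP(B)\log\frac1{\bbP'(B)} - \log 2 \geq \frac12\log\frac1{\bbP'(B)} - \log 2\,.
\end{align*}
Rearranging gives the result.
\end{proof}

\end{document}
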